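\documentclass{amsart}
\usepackage{times,amssymb,array}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\Spin{\mathrm{Spin}}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\fn{\mathfrak n}
\def\Re{\mathrm{Re}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Notation}[Lemma]{Notation}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}

\title{Twisted Langlands $L$-functions and non-automorphic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split almost simple group over a global function field.
With the exception of nineteen groups of small rank, we show that
$G(\A)$ has tempered irreducible representations that differ from every
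automorphic representation at infinitely many places, although all
their non-trivial Langlands $L$-functions, twisted by any Hecke
character, are polynomials with the expected functional equations. The
untwisted functions satisfy the Riemann hypothesis, and the Satake
parameters obey the Sato--Tate law. Twists by cusp forms of higher rank
can be included. In particular, for $n\ge9$ the $\GL_n\times\GL_1$
converse conjecture of Cogdell and Piatetski-Shapiro fails over every
function field, even if all Langlands $L$-functions are added to its
hypotheses.
\end{abstract}

\maketitle

\section{Introduction and statements of results}

Let $F$ be a global field with adele ring $\A$, let $G$ be a split
reductive group over $F$, and let $\Pi=\otimes'_v\Pi_v$ be an
irreducible admissible representation of $G(\A)$. A representation $r$
of the dual group $\widehat G$ and a cuspidal representation $\tau$ of
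$\GL_m(\A)$ give rise to a Langlands $L$-function $L(s,\Pi,r,\tau)$.
Its definition is local, so it makes sense whether or not $\Pi$ is
automorphic. A converse theorem deduces the automorphy of $\Pi$ from the
analytic continuation and functional equations of enough of these
functions.

The first results for $\GL_2$ are due to Hecke \cite{Hecke} and Weil
\cite{Weil}, and their hypotheses are still being weakened
\cite{AK,BLZ}. For $\GL_3$, Jacquet, Piatetski-Shapiro and Shalika
\cite{JPSS1} proved that the twists of the standard $L$-function by
characters suffice. For $\GL_n$, Cogdell and Piatetski-Shapiro showed
that one may take $m\le n-1$ \cite{CPS1}, and later $m\le n-2$
\cite{CPS2}. Several cases of functoriality rest on these theorems; see
\cite{CPS3}.

The last section of \cite{CPS2} contains two conjectures. The first,
attributed to Jacquet, is that $m\le n/2$ suffices. The second is that
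twists by characters alone force $\Pi$ to agree with an automorphic
representation at almost all places. Agreement at all places cannot be
expected for $n\ge4$, because of examples of Piatetski-Shapiro
\cite{PS}. Those examples have the same twisted $L$-functions as an
automorphic representation and do not contradict the conjecture. We know
of no published counterexample.

All these statements use only the standard representation $r$. One may
hope for a converse theorem that uses every $r$. Such a hypothesis is
far stronger, and it makes sense for every group. The purpose of this
article is to show that over a function field even this hypothesis is
insufficient, for all but finitely many almost simple groups, unless
twists of large rank are used.

The reason is a count of parameters. Over a function field with $q$
constants, $L(s,\Pi,r,\tau)$ should be a polynomial in $q^{-s}$ of
degree about $nD$, where $n=\dim r$ and $D$ is the degree of the
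conductor of $\tau$. The functional equation leaves the first half of
the coefficients free. Hence $\tau$ imposes a condition on the places of
degree $k$ only when $nD$ is at most about $2k$. There are at most about
$q^{2(m+1)k/n}$ such $\tau$ of rank $m$, against $q^k/k$ places. When
the number of conditions is below $q^{k/2}$, the theorems of Deligne and
Lafforgue show that they are independent. We solve them exactly, one
degree at a time, by perturbing random Satake parameters. The main work
is to keep the infinitely many other $L$-functions under control until
their turn comes. Linear problems with a similar surplus of parameters
occur in Hecke's work on groups of infinite covolume \cite{Hecke} and in
Fourier interpolation \cite{KNS}.

\begin{Notation}
From now on, $F$ is the function field of a smooth projective
geometrically connected curve of genus $g$ over $\F_q$. The group
$G\ne1$ is split and semisimple, and has no almost simple factor of rank
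one. We fix a maximal compact subgroup $K$ of $\widehat G(\C)$ and a
maximal torus $T$ of $K$. We write $\cR$ for the set of non-trivial
irreducible representations of $\widehat G$. A \emph{cuspidal
representation of rank $m$} is a unitary cuspidal automorphic
representation of $\GL_m(\A)$. A tilde denotes the contragredient.
\end{Notation}

\begin{Definition}
Given a place $v_0$ and elements $t_v\in T$ for $v\ne v_0$, let
$\Pi=\Pi(v_0,t)$ be the representation of $G(\A)$ that is Steinberg at
$v_0$ and unramified with Satake parameter $t_v$ at $v\neq v_0$. It is
tempered at every place. Its local parameters
$\phi_v:W_{F_v}\times\SL_2(\C)\to\widehat G(\C)$ are as follows. For
$v\ne v_0$, the parameter is unramified and sends Frobenius to $t_v$. At
$v_0$, it is trivial on $W_{F_{v_0}}$ and is the principal homomorphism
on $\SL_2(\C)$. We let $r(\Pi)$ be the representation of
$\GL_{\dim r}(\A)$ with local parameters $r\circ\phi_v$.

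If $\tau$ is a cuspidal representation with local parameters $\sigma_v$
\cite{LRS}, we put
$$
 L(s,\Pi,r,\tau)=\prod_vL\big(s,(r\circ\phi_v)\otimes\sigma_v\big),
 \qquad \Re\,s>1,
$$
and define $\varepsilon(s,\Pi,r,\tau)$ in the same way. We call this
$L$-function \emph{nice} if it and $L(s,\Pi,\tilde r,\tilde\tau)$ are
polynomials in $q^{-s}$ and
$$
 L(s,\Pi,r,\tau)=\varepsilon(s,\Pi,r,\tau)\,
 L(1-s,\Pi,\tilde r,\tilde\tau).
$$
Two representations are \emph{nearly equivalent} if they agree at almost
all places. A representation is \emph{quasi-automorphic} if it is nearly
equivalent to an automorphic representation, cuspidal or not.
\end{Definition}

Our main result is the following.

\begin{Theorem}\label{theorem 1}
Let $M\ge1$ and $\epsilon>0$, and let $\cT_0$ be a finite set of
cuspidal representations, of any ranks, containing the trivial
character. For every place $v_0$ of sufficiently large degree, there are
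uncountably many representations $\Pi=\Pi(v_0,t)$, no two nearly
equivalent, with the following properties.
\begin{enumerate}
\item For all $r\in\cR$ and $\tau\in\cT_0$, the function
$L(s,\Pi,r,\tau)$ is nice, and its zeros lie on $\Re\,s=1/2$.
\item For all $r\in\cR$ and all cuspidal $\tau$ of rank $m\le M$ with
$4m+5\le\dim r$, the function $L(s,\Pi,r,\tau)$ is nice, and its zeros
satisfy $|\Re\,s-1/2|<\epsilon$.
\item As $k\to\infty$, the $t_v$ with $\deg v=k$ become equidistributed
among the conjugacy classes of $K$ with respect to Haar measure.
\item Neither $\Pi$ nor any $r(\Pi)$ with $r\in\cR$ is
quasi-automorphic.
\end{enumerate}
\end{Theorem}

No restriction is placed on the ramification of $\tau$ in (2), and there
are no exceptional $\tau$. For converse theorems, the consequence is as
follows.

\begin{Theorem}\label{theorem 2}
Let $G$ be any split almost simple group over $F$ whose dual group is
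not one of the nineteen groups
\begin{gather*}
 \SL_n\ (2\le n\le8),\quad \PGL_2,\quad \PGL_3,\quad
 \Sp_4,\quad\Sp_6,\quad\Sp_8,\\
 \SO_n\ (5\le n\le8),\quad \Spin_7,\quad\Spin_8,\quad G_2.
\end{gather*}
Let $n_G$ be the least dimension of an element of $\cR$, and put
$m_G=\lfloor(n_G-5)/4\rfloor$, so that $m_G\ge1$. Then $G(\A)$ has a
tempered irreducible admissible representation $\Pi$ that is not
quasi-automorphic, such that $L(s,\Pi,r,\tau)$ is nice for every
$r\in\cR$ and every cuspidal $\tau$ of rank at most $m_G$. Moreover,
every untwisted function $L(s,\Pi,r)$ satisfies the Riemann hypothesis.
\end{Theorem}

\section{Examples}

\subsection{Example 1}
Let $G=\PGL_n$ with $n\ge9$, so that $\widehat G=\SL_n$ and $n_G=n$. We
regard $\Pi$ as a generic representation of $\GL_n(\A)$ with trivial
central character. For the standard representation $r$, our local
factors are the Rankin--Selberg factors of $\Pi\times\tau$ \cite{LRS}.
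Thus $\Pi$ satisfies the hypotheses of the second conjecture of
\cite{CPS2}, but not its conclusion. Also, twists of rank at most
$(n-5)/4$ do not suffice, so the bound $n/2$ in the first conjecture has
the right order of magnitude.

The other familiar tests do not detect $\Pi$ either. The function
$$
 L(s,\Pi\times\widetilde\Pi)=\zeta_F(s)L(s,\Pi,\mathrm{Ad})
$$
has a simple pole at $s=1$. All symmetric powers, and all exterior
powers of degree less than $n$, are nice after twisting by any
character.

\subsection{Example 2}
Let $G=\SO_{2n+1}$ with $n\ge5$, and let $r$ be the standard
representation of $\Sp_{2n}$. Then $r(\Pi)$ is self-dual. Its exterior
square $L$-function is $\zeta_F(s)$ times a polynomial with no zero off
the critical line, so it has the pole at $s=1$ expected of a transfer
from $G$. Its twists of rank at most $(2n-5)/4$ are nice, and yet it is
not quasi-automorphic. The same holds for $\Sp_{2n}$ and $\SO_{2n}$,
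with the symmetric square in place of the exterior square. So the rank
of the twists in a converse theorem for classical groups must also grow
linearly with $n$.

\subsection{A table of twisting ranks}
The following table gives the values in Theorem \ref{theorem 2} for
several groups. The groups $E_6$ and $E_7$ are of adjoint type.
$$ \extrarowheight3pt
\begin{array}{c||c|c}\hline\hline
G & n_G & m_G\\ \hline\hline
\PGL_n,\ n\ge9 & n & \lfloor(n-5)/4\rfloor\\
\SL_n,\ n\ge4 & n^2-1 & \lfloor(n^2-6)/4\rfloor\\
\Sp_{2n},\ n\ge4 & 2n+1 & \lfloor(n-2)/2\rfloor\\
\SO_{2n+1},\ \SO_{2n},\ n\ge5 & 2n & \lfloor(2n-5)/4\rfloor\\ \hline
F_4 & 26 & 5\\
E_6 & 27 & 5\\
E_7 & 56 & 12\\
E_8 & 248 & 60\\ \hline\hline
\end{array}
$$

\begin{Remark}
The count in the introduction suggests that $4m+5$ could be replaced by
$2m+3$. We do not prove this, since the Riemann hypothesis gives the
independence of only about $q^{k/2}$ conditions. In particular, we do
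not decide the second conjecture of \cite{CPS2} for $4\le n\le8$, and we
prove nothing over number fields.
\end{Remark}

\section{Proof of Theorems}

\subsection{Preliminary}
Twisting $\tau$ by $|\det|^{ix}$, with $x$ real, only shifts $s$. We
increase $M$ so that it bounds the ranks in $\cT_0$, and choose a set
$\cT$ of representatives for the cuspidal representations of rank at
most $M$ modulo these twists. We take $\cT$ to contain the trivial
character and to be stable under the contragredient. This is possible,
because if $\tilde\tau\simeq\tau\otimes|\det|^{ix}$, then
$\tau\otimes|\det|^{ix/2}$ is self-dual. We may assume that $\cT_0$ is a
subset of $\cT$ stable under the contragredient. Implied constants will
depend only on $F$, $G$, $M$ and $\cT_0$.

For $\tau\in\cT$, let $D(\tau)$ be the degree of its conductor, and let
$a_\tau(v)$ be the coefficient of $q^{-s\deg v}$ in $L(s,\tau_v)$. The
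numbers $z$ with $\tau\otimes z^{\deg}\simeq\tau$ form a group of roots
of unity. Its order $e(\tau)$ divides the rank of $\tau$, as one sees
from the central character.

We use Lafforgue's theorem \cite{Lafforgue} in the following form. Each
$\tau\in\cT$ is tempered at every place, and corresponds, compatibly
with the local correspondence, to an irreducible $\ell$-adic Weil sheaf
$\sigma_\tau$. This sheaf is lisse outside the conductor and is pure of
weight zero for a fixed isomorphism
$\overline{\mathbb Q}_\ell\simeq\C$. In particular $|a_\tau(v)|\le M$
and $a_{\tilde\tau}(v)=\overline{a_\tau(v)}$.

\begin{Lemma}\label{lemma: orthogonality}
For $\tau,\tau'\in\cT$ and $k\ge1$, we have
$$
 \frac k{q^k}\sum_{\deg v=k}a_\tau(v)\overline{a_{\tau'}(v)}
 =J+O\big((1+D(\tau)+D(\tau'))q^{-k/2}\big),
$$
where $J=e(\tau)$ if $\tau=\tau'$ and $e(\tau)\mid k$, and $J=0$
otherwise.
\end{Lemma}

\begin{proof}
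Put $D=1+D(\tau)+D(\tau')$. Let $U$ be the affine curve obtained by
removing one fixed place and the places where $\tau$ or $\tau'$
ramifies. Let $\sigma=\sigma_\tau\otimes\sigma_{\tau'}^\vee$. The sum of
the Frobenius traces of $\sigma$ over $U(\F_{q^k})$ is
$k\sum_{\deg v=k}a_\tau(v)\overline{a_{\tau'}(v)}+O(q^{k/2}+D)$. We
evaluate it by the trace formula.

Since $\sigma$ is semisimple, Schur's lemma shows that the eigenvalues
on $H^2_c$ are the numbers $qz$ with
$\sigma_\tau\simeq\sigma_{\tau'}\otimes z^{\deg}$, each taken once. They
contribute $Jq^k$. The Swan conductor of $\sigma$ is at most $M$ times
the sum of those of its factors. Hence $\dim H^1_c\ll D$ by the
Grothendieck--Ogg--Shafarevich formula. The eigenvalues on $H^1_c$ have
absolute value at most $q^{1/2}$ by \cite[3.3.4]{Deligne}.
\end{proof}

The next bound comes from Harder's argument \cite{Harder} on the support
of cusp forms.

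\begin{Lemma}\label{lemma: count}
The number of $\tau\in\cT$ of rank $m$ with $D(\tau)\le D$ is
$O\big((1+D)^mq^{(m+1)D}\big)$.
\end{Lemma}

\begin{proof}
There are $O(q^D)$ possible conductors $\fn$. Fix one, and twist $\tau$
so that its central character is trivial on a fixed idele of degree one.
By \cite{JPSS2}, $\tau$ has a non-zero vector fixed by the group
$K_1(\fn)$ of integral matrices with last row congruent to
$(0,\dots,0,1)$ modulo $\fn$. This group has index at most $q^{mD}$ in
the standard maximal compact subgroup. Our vector is therefore a
function on the vector bundles $\cE$ of rank $m$ and degree in $[0,m)$,
each equipped with one of at most $q^{mD}$ level structures. Different
$\tau$ give linearly independent functions. It remains to show that they
are supported on $O((1+D)^m)$ bundles.

Suppose that two consecutive Harder--Narasimhan slopes of $\cE$ differ
by more than $2g+D$, and let $\cE'\subset\cE$ be the corresponding step.
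By Serre duality, $\mathrm{Ext}^1(\cE/\cE',\cE'(-\fn))=0$. This says
that the integrand in the constant term along the parabolic subgroup
attached to $\cE'$ is constant. So every cusp form of level $\fn$
vanishes at $\cE$.

For the remaining bundles, all slopes are $O(1+D)$. The filtration
splits wherever consecutive slopes differ by more than $2g$. Hence $\cE$
is a sum of at most $m$ bundles in which consecutive slopes differ by at
most $2g$. Up to twisting by powers of a line bundle of degree one,
there are finitely many such summands. So each summand has $O(1+D)$
possibilities.
\end{proof}

We now turn to the characters $\chi_r$ of $K$. Let $h$ be the rank of
$K$, let $\nu$ be the number of positive roots, and let $W$ be the Weyl
group. Give $K$ a bi-invariant metric. On $T$ we put
$$
 \Delta(t)=\prod_{a>0}\big(1-a(t)^{-1}\big),\qquad
 d\mu=|W|^{-1}|\Delta(t)|^2\,dt,
$$
where $a$ runs over the positive roots and $dt$ is the Haar probability
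measure. Then $\mu$ is the Sato--Tate measure. The dot product on the
Lie algebra $\mathfrak t$ of $T$ is extended bilinearly to
$\mathfrak t\otimes\C$.

\begin{Lemma}\label{lemma: characters}
Let $r,r'\in\cR$ and $n=\dim r$.
\begin{enumerate}
\item There are $O(Y^{h/2})$ elements of $\cR$ of dimension at most $Y$.
\item We have
$\int_T\nabla\chi_r\cdot\overline{\nabla\chi_{r'}}\,d\mu
=c_r\delta_{rr'}$, where $1\ll c_r\ll n$.
\item On $T$, we have $|\nabla\chi_r|\ll n^2$ and
$$
 |\chi_r|\ll|\Delta|^{-1},\qquad |\nabla\chi_r|\ll n|\Delta|^{-2},
 \qquad|\nabla^2\chi_r|\ll n|\Delta|^{-3}.
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\varrho$ be half the sum of the positive roots, and let $\Lambda$
be the highest weight of $r$ plus $\varrho$. Some simple coroot
$a^\vee$ has $\langle\Lambda,a^\vee\rangle\gg|\Lambda|$. Since there is
no factor of rank one, there is a simple coroot $b^\vee$ such that
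$a^\vee+b^\vee$ is a coroot. Thus two factors in Weyl's dimension
formula are $\gg|\Lambda|$, and the others are at least $1$. Hence
$|\Lambda|^2\ll n$, which gives (1).

On $K$, the function $\chi_r$ is an eigenfunction of the positive
Laplacian, with eigenvalue $c_r=|\Lambda|^2-|\varrho|^2$. The gradient
of a class function at a regular point of $T$ is tangent to $T$. So (2)
follows from integration by parts on $K$ and Weyl's integration formula.

For (3), note that $\chi_r$ is a sum of $n$ characters of $T$ of norm
$O(|\Lambda|)$, and that $\Delta\chi_r$ is a signed sum of $|W|$ such
characters. Now differentiate.
\end{proof}

\subsection{Degrees and root numbers}
By a \emph{pair} we mean an element $\alpha=(r,\tau)$ of
$\cR\times\cT$. We write $n=\dim r$, $m$ for the rank of $\tau$, and
$$
 D=D(\tau),\qquad\|\alpha\|=n(1+D),\qquad
 \bar\alpha=(\tilde r,\tilde\tau).
$$
In the variable $u=q^{1/2-s}$, we expand
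$$
 L(s,\Pi,r,\tau)=L_\alpha(u)
 =\exp\Big(\sum_{k\ge1}p_k(\alpha)\frac{u^k}k\Big).
$$
Only places whose degree divides $k$ contribute to $p_k(\alpha)$. If
$v\ne v_0$ and $k=j\deg v$, the contribution of $v$ is
\begin{equation}\label{equation: local term}
 q^{-k/2}(\deg v)\,\chi_r(t_v^j)\sum_i y_i^j,
\end{equation}
where the $y_i$ are the inverse roots of $L(s,\tau_v)$. By temperedness,
the contribution of any place, including $v_0$, is
$O(nq^{-k/2}\deg v)$. We have $p_k(\bar\alpha)=\overline{p_k(\alpha)}$.
Moreover, $p_k(\alpha)=0$ unless $e(\tau)\mid k$, whatever the $t_v$ may
be.

\begin{Lemma}\label{lemma: conductor}
We have $\varepsilon(s,\Pi,r,\tau)=w_\alpha u^{N_\alpha}$, where
$|w_\alpha|=1$, and $w_\alpha$ and $N_\alpha$ do not depend on the
$t_v$. Also $w_{\bar\alpha}=\overline{w_\alpha}$,
$N_{\bar\alpha}=N_\alpha$ and $e(\tau)\mid N_\alpha$. If
$\deg v_0\ge4\dim G$, then
$$
 N_\alpha\ge n(D-2M),\qquad
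 N_\alpha\ge\frac{n\deg v_0}{2\dim G}\ge n,\qquad
 \|\alpha\|\ll N_\alpha.
$$
\end{Lemma}

\begin{proof}
We use the standard properties of local constants \cite{Tate}. At
$v\ne v_0$, the local constant is the $n$th power of that of $\sigma_v$,
times a power of $\det r(t_v)$. This determinant is $1$, since
$\widehat G$ is semisimple. The determinants of the local parameters
form the $n$th power of the central character of $\tau$, so the global
product does not depend on the additive character. The parameters are
bounded on the Weil groups, which gives $|w_\alpha|=1$ and the
statements about $\bar\alpha$. Invariance under the self-twists of
$\tau$ gives $e(\tau)\mid N_\alpha$.

We have $N_\alpha=nm(2g-2)+\sum_vf_v\deg v$, where $f_v$ is the
conductor exponent of $(r\circ\phi_v)\otimes\sigma_v$. The exponent of a
parameter $V$ is
$$
 f(V)=\mathrm{Swan}(V)+\dim V-b(V^I),
$$
where $I$ is the inertia group and $b$ counts irreducible
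$\SL_2$-summands. Put $U=r\circ\phi_v$. It is trivial on $I$, and the
Clebsch--Gordan formula gives
$$
 b(U\otimes\sigma_v^I)\le\min\big(n\,b(\sigma_v^I),\,m\,b(U)\big).
$$
Therefore $f_v\ge nf(\sigma_v)$ and $f_v\ge m(n-b(U))$. The first of
these gives the first inequality.

At $v_0$, the number $n-b(U)$ is the rank of a principal nilpotent
element acting in $r$. This element has a non-zero component in every
simple factor, so its conjugates contain a basis of the Lie algebra of
$\widehat G$. The elements of that basis have no common kernel in $r$.
Hence $n-b(U)\ge n/\dim G$, and $N_\alpha\ge nm(\deg v_0/\dim G-2)$.
This gives the second inequality, and the third follows from the first
two.
\end{proof}

\subsection{Completing a power series to a polynomial}
Let $N\ge1$ and $|w|=1$, and let complex numbers $p_k$ be given for
$1\le k<N/2$. We put
\begin{equation}\label{equation: P}
\begin{split}
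 E(u)&=\exp\Big(\sum_{k<N/2}p_k\frac{u^k}k\Big)=\sum_{j\ge0}E_ju^j,\\
 P(u)&=\sum_{j<N/2}E_ju^j+w\sum_{j<N/2}\overline{E_j}\,u^{N-j}.
\end{split}
\end{equation}
The polynomial $P$ has degree $N$, agrees with $E$ in degrees less than
$N/2$, and satisfies $P(u)=wu^N\overline{P(1/\bar u)}$. The second part
of the next lemma uses a classical criterion (see \cite{LS}), which was
applied to period polynomials in \cite{ER}.

\begin{Lemma}\label{lemma: zeros}
Let $\kappa>1$ and $\rho>0$. Assume that
$2\kappa^{-N/4}<1-\kappa^{-1}$ and
\begin{equation}\label{equation: small}
 \sum_{k<N/2}|p_k|(\kappa\rho)^k\le\frac N8\log\kappa.
\end{equation}
If $\kappa\rho\le1$, the zeros of $P$ satisfy $\rho<|u|<1/\rho$. If
$\rho=1$, they satisfy $|u|=1$.
\end{Lemma}

\begin{proof}
For $|u|\le\kappa\rho$, we have
$\kappa^{-N/8}\le|E(u)|\le\kappa^{N/8}$. Hence
$|E_j|\le\kappa^{N/8}(\kappa\rho)^{-j}$. Write $P=A+B$ according to the
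two sums in \eqref{equation: P}. For $|u|\le\rho$,
$$
 |E(u)-A(u)|\le\kappa^{N/8}\sum_{j\ge N/2}\kappa^{-j}
 <\tfrac12\kappa^{-N/8}.
$$
Suppose that $\kappa\rho\le1$. For $j<N/2$ we then have
$|E_j|\rho^{N-j}\le\kappa^{N/8}\kappa^{-(N-j)}$, so $|B(u)|$ satisfies
the same bound. Thus $P$ has no zero in $|u|\le\rho$.

Suppose that $\rho=1$. Then $A$ has no zero in the closed unit disc. The
function $B/A$ vanishes at $0$ and has modulus $1$ on the unit circle.
Thus $|B/A|<1$ in the open disc, and $P$ has no zero there.

In both cases we conclude by the symmetry $u\mapsto1/\bar u$.
\end{proof}

\subsection{The places of a single degree}
We fix the exponents
$$
 \delta=\frac1{8M+11},\qquad\gamma=\frac\delta5,\qquad
 \beta=\frac\gamma{4h+8}\le\frac\gamma{16}.
$$
Let $X=q^k$, and let $V$ be the set of places of degree $k$ with at most
two places removed. For $t\in T^V$ and a pair $\alpha$, put
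$$
 S_\alpha(t)=kX^{-1/2}\sum_{v\in V}\chi_r(t_v)a_\tau(v).
$$
This is the contribution of $V$ to $p_k(\alpha)$.

\begin{Lemma}\label{lemma: one degree}
The following holds for all sufficiently large $k$. Let $\cC$ be a set
of at most $X^{1/2-\delta}$ pairs, stable under
$\alpha\mapsto\bar\alpha$, each with $e(\tau)\mid k$, $n\le X^\beta$ and
$D\le X^\beta$. For $\alpha\in\cC$, let $b_\alpha\in\C$ satisfy
$b_{\bar\alpha}=\overline{b_\alpha}$ and $|b_\alpha|\le X^{2\beta}$.
Then there is $t\in T^V$ such that
\begin{enumerate}
\item $S_\alpha(t)=b_\alpha$ for all $\alpha\in\cC$;
\item $S_\alpha(t)\ll k^2(1+D)(1+nX^{-\beta})$ for all pairs
$\alpha\notin\cC$;
\item $|\Delta(t_v^2)|\ge X^{-\beta}$ for all but at most
$X^{1-\beta/(2\nu)}$ places $v\in V$.
\end{enumerate}
\end{Lemma}

The proof has three steps. Throughout, $k$ is large, so that
$|V|\le X$.

\subsubsection{A random starting point}
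Let $x_v$, $v\in V$, be independent random points of $T$ with law $\mu$.
Put $\Omega=\{t\in T:|\Delta(t)|\ge X^{-\gamma}\}$, so that
$\mu(T\setminus\Omega)\le X^{-2\gamma}$. For a pair $\alpha$ and for
$\alpha'=(r',\tau')\in\cC$, define
$$
 \xi_\alpha(v)=1_\Omega(x_v)\,a_\tau(v)\nabla\chi_r(x_v),\qquad
 \Gamma_{\alpha\alpha'}=\frac kX\sum_{v\in V}
 \xi_\alpha(v)\cdot\overline{\xi_{\alpha'}(v)}.
$$
By Lemma \ref{lemma: characters}, we have
$|\xi_\alpha(v)|\ll nX^{2\gamma}$ and
$|\xi_{\alpha'}(v)|\ll X^{2\beta}$.

The variables $\chi_r(x_v)a_\tau(v)$ have mean $0$, variance at most
$M^2$, and modulus at most $Mn$. Let $L=A(k+D)$, where $A$ is a large
constant. Outside an event of probability $O(e^{-L})$, Bernstein's
inequality bounds their sum by $O(\sqrt{XL}+nL)$. This gives
\begin{equation}\label{equation: random sum}
 S_\alpha(x)\ll k^2(1+D)(1+nX^{-1/2}).
\end{equation}
With the same exceptional probability, Hoeffding's inequality gives
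\begin{equation}\label{equation: random Gram}
 \Gamma_{\alpha\alpha'}-\mathbb E\,\Gamma_{\alpha\alpha'}
 \ll\frac kX\,nX^{2\gamma+2\beta}\sqrt{XL}
 \ll\|\alpha\|X^{3\gamma-1/2}.
\end{equation}
We sum the exceptional probabilities over all $\alpha$ with $n\le X^2$
and all $\alpha'\in\cC$. The total is
$O\big(X^{h+1}e^{-Ak}\sum_\tau e^{-AD(\tau)}\big)$, which tends to $0$
by Lemma \ref{lemma: count} if $A$ is large enough.

Next, with probability at least $1-1/X$,
\begin{equation}\label{equation: walls}
 |\Delta(x_v)|\ge1/X\quad\text{for all }v\in V.
\end{equation}
Finally, if $|\Delta(t^2)|<2X^{-\beta}$, then one of the $\nu$ factors
of $\Delta(t^2)$ is $O(X^{-\beta/\nu})$. The set of such $t$ has measure
$O(X^{-\beta/\nu})$. By Markov's inequality, with probability tending to
$1$,
\begin{equation}\label{equation: squares}
 \#\{v\in V:|\Delta(x_v^2)|<2X^{-\beta}\}\le X^{1-\beta/(2\nu)}.
\end{equation}
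We fix a point $x$ satisfying \eqref{equation: walls} and
\eqref{equation: squares}, and satisfying \eqref{equation: random sum}
and \eqref{equation: random Gram} for all $\alpha$ with $n\le X^2$ and
all $\alpha'\in\cC$.

\subsubsection{The matrix $\Gamma$ is almost diagonal}
The expectation of $\Gamma_{\alpha\alpha'}$ is the product
$$
 \int_\Omega\nabla\chi_r\cdot\overline{\nabla\chi_{r'}}\,d\mu\ \times\
 \frac kX\sum_{v\in V}a_\tau(v)\overline{a_{\tau'}(v)}.
$$
By Lemma \ref{lemma: characters} and the Cauchy--Schwarz inequality on
$T\setminus\Omega$, the first factor is
$c_r\delta_{rr'}+O(nX^{2\beta-\gamma})$. By Lemma
\ref{lemma: orthogonality}, the second is
$e(\tau)\delta_{\tau\tau'}+O((1+D)X^{\beta-1/2})$. Put
$d_\alpha=c_re(\tau)$, so that $1\ll d_\alpha\ll n$. For $n\le X^2$, we
obtain from \eqref{equation: random Gram} that
$$
 \Gamma_{\alpha\alpha'}-d_\alpha\delta_{\alpha\alpha'}
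 \ll\|\alpha\|\big(X^{2\beta-\gamma}\delta_{\tau\tau'}
 +X^{3\gamma-1/2}\big).
$$
There are $O(X^{h\beta})$ pairs $\alpha'\in\cC$ with $\tau'=\tau$, and
$(h+2)\beta=\gamma/4$. Also $3\gamma-\delta=-2\gamma$. Therefore
\begin{equation}\label{equation: row sum}
 \sum_{\alpha'\in\cC}
 \big|\Gamma_{\alpha\alpha'}-d_\alpha\delta_{\alpha\alpha'}\big|
 \le\|\alpha\|X^{-\gamma/2}\qquad(n\le X^2).
\end{equation}

\subsubsection{The correction}
Let $Z$ be the compact convex set of all $z\in\C^\cC$ with
$z_{\bar\alpha}=\overline{z_\alpha}$ and $|z_\alpha|\le X^{3\beta}$. We
set $z_\alpha=0$ for $\alpha\notin\cC$. For $z\in Z$, put
$$
 \eta_v=X^{-1/2}\sum_{\alpha'\in\cC}z_{\alpha'}
 \overline{\xi_{\alpha'}(v)},\qquad t_v(z)=x_v\exp\eta_v.
$$
Since $\xi_{\bar\alpha}=\overline{\xi_\alpha}$, the vector $\eta_v$ is
real, and $t_v(z)\in T$. We have $\eta_v=0$ if $x_v\notin\Omega$, and in
all cases
\begin{equation}\label{equation: eta}
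 |\eta_v|\ll X^{-\delta+5\beta}\le X^{-4\gamma}.
\end{equation}
So if $\eta_v\neq0$, then $|\Delta|\ge X^{-\gamma}/2$ on the segment
from $x_v$ to $t_v(z)$. By \eqref{equation: row sum},
$$
 k\sum_{v\in V}|\eta_v|^2=\sum_{\alpha,\alpha'\in\cC}
 \overline{z_\alpha}\,\Gamma_{\alpha\alpha'}z_{\alpha'}
 \ll X^{1/2-\delta+7\beta}.
$$
Taylor's formula and the bound for $\nabla^2\chi_r$ in Lemma
\ref{lemma: characters} now give
$$
 S_\alpha(t(z))=S_\alpha(x)
 +\sum_{\alpha'\in\cC}\Gamma_{\alpha\alpha'}z_{\alpha'}
 +O\big(nX^{3\gamma-\delta+7\beta}\big).
$$
Using \eqref{equation: row sum} again, together with $\gamma\ge16\beta$,
we find that
\begin{equation}\label{equation: Taylor}
 S_\alpha(t(z))=S_\alpha(x)+d_\alpha z_\alpha
 +O\big(\|\alpha\|X^{-5\beta}\big)\qquad(n\le X^2).
\end{equation}

Consider the continuous map $\Phi:Z\to\C^\cC$ given by
$$
 \Phi(z)_\alpha=z_\alpha
 +d_\alpha^{-1}\big(b_\alpha-S_\alpha(t(z))\big).
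$$
It satisfies $\Phi(z)_{\bar\alpha}=\overline{\Phi(z)_\alpha}$. By
\eqref{equation: random sum} and \eqref{equation: Taylor}, we have
$\Phi(z)_\alpha\ll X^{2\beta}$. Hence $\Phi$ maps $Z$ into itself, and
by Brouwer's theorem it has a fixed point $z$. We take $t=t(z)$, so that
(1) holds.

For $n\le X^2$, assertion (2) follows from \eqref{equation: random sum}
and \eqref{equation: Taylor}. For $n>X^2$, we use that
$|\Delta(t_v)|\ge1/X$ for all $v$. This holds by
\eqref{equation: walls} if $\eta_v=0$, and by the bound
$|\Delta|\ge X^{-\gamma}/2$ otherwise. Then $\chi_r(t_v)\ll X$, and
$$
 S_\alpha(t)\ll kX^{3/2}\le knX^{-1/2}.
$$
Assertion (3) follows from \eqref{equation: squares} and
\eqref{equation: eta}. This proves Lemma \ref{lemma: one degree}.
\qed

\subsection{Proof of Theorem \ref{theorem 1}}
We may assume that $\epsilon\le\beta/(4\nu)$. Put
$\kappa=q^{\epsilon/2}$. We say that a pair is of \emph{type I} if
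$\tau\in\cT_0$, and of \emph{type II} if $\tau\notin\cT_0$ and
$4m+5\le n$. Only these pairs will be considered. We set $\rho_\alpha=1$
for type I and $\rho_\alpha=q^{-\epsilon}$ for type II.

We first fix a large integer $k_0$, independently of $v_0$, and then
take $\deg v_0$ large in terms of $k_0$. By Lemma
\ref{lemma: conductor}, we may assume that every pair satisfies
$N_\alpha>2k_0$ and $2\kappa^{-N_\alpha/4}<1-\kappa^{-1}$. For each
$k>k_0$, we fix a place $v_k\ne v_0$ of degree $k$. The elements $t_v$
with $\deg v\le k_0$, and all the elements $t_{v_k}$, are chosen
arbitrarily.

\subsubsection{The inductive statement}
Once the $t_v$ with $\deg v<N_\alpha/2$ are known, we let $P_\alpha$ be
the polynomial \eqref{equation: P} formed with $N_\alpha$, $w_\alpha$
and the $p_k(\alpha)$. We write
$$
 P_\alpha(u)=\exp\Big(\sum_{k\ge1}p_k^*(\alpha)\frac{u^k}k\Big).
$$
By Lemma \ref{lemma: conductor}, we have
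$p^*_k(\bar\alpha)=\overline{p^*_k(\alpha)}$, and $P_\alpha$ is a
polynomial in $u^{e(\tau)}$. For $k=k_0+1,k_0+2,\dots$, we shall choose
the remaining $t_v$ of degree $k$ so that
\begin{align}
 p_k(\alpha)&=p_k^*(\alpha)&&\text{if }N_\alpha\le2k,
 \label{equation: A}\\
 |p_k(\alpha)|\rho_\alpha^k&\le Ck^2N_\alpha q^{-\epsilon k}
 &&\text{if }N_\alpha>2k\text{ and }k>2k_0.\label{equation: B}
\end{align}
Here $C$ is a constant that depends only on $F$, $G$, $M$ and $\cT_0$.

Suppose that \eqref{equation: B} is known for a pair $\alpha$ in all
degrees less than $N_\alpha/2$. For $k\le2k_0$, we use the trivial bound
$p_k(\alpha)\ll nq^{k/2}$. With Lemma \ref{lemma: conductor}, this gives
$$
 \frac1{N_\alpha}\sum_{k<N_\alpha/2}
 |p_k(\alpha)|(\kappa\rho_\alpha)^k
 \ll\frac{q^{2k_0}}{\deg v_0}+\sum_{k>2k_0}k^2q^{-\epsilon k/2}.
$$
Our choice of $k_0$, and then of $\deg v_0$, makes the right side so
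small that \eqref{equation: small} holds. By Lemma \ref{lemma: zeros},
the zeros of $P_\alpha$ lie on $|u|=1$ for type I, and in
$q^{-\epsilon}<|u|<q^\epsilon$ for type II. In particular,
\begin{equation}\label{equation: target}
 |p_k^*(\alpha)|\le N_\alpha q^{\epsilon k}\qquad\text{for all }k.
\end{equation}

\subsubsection{The inductive step}
Let $k>k_0$, and suppose that all lower degrees have been treated. Let
$V$ consist of the places of degree $k$ other than $v_0$ and $v_k$. Then
$$
 p_k(\alpha)=S_\alpha(t)+R_\alpha,
$$
where $R_\alpha\ll n$ is already determined. If $e(\tau)\nmid k$, then
\eqref{equation: A} and \eqref{equation: B} hold automatically. Among
the pairs with $e(\tau)\mid k$, let $\cC$ consist of the following two
kinds.
\begin{enumerate}
\item[(a)] The pairs with $N_\alpha\le2k$. For these we put
$b_\alpha=p_k^*(\alpha)-R_\alpha$.
\item[(b)] The pairs of type I with $N_\alpha>2k$ and $n\le X^\beta$.
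For these we put $b_\alpha=-R_\alpha$.
\end{enumerate}

We check the hypotheses of Lemma \ref{lemma: one degree}. In case (a),
Lemma \ref{lemma: conductor} gives $n\le2k$ and $D\le2k/n+2M$. In case
(b), $D$ is bounded. Hence $n,D\le X^\beta$ in both cases, and
$|b_\alpha|\le X^{2\beta}$ by \eqref{equation: target}. There are
$O(X^{h\beta})$ pairs of type I in $\cC$. For a pair of type II in
$\cC$,
$$
 (m+1)D\le\frac{2(m+1)k}{4m+5}+O(1)
 \le\Big(\frac12-\frac1{8M+10}\Big)k+O(1).
$$
By Lemmas \ref{lemma: count} and \ref{lemma: characters}, there are
$O(k^{M+h}X^{1/2-1/(8M+10)})$ such pairs. Thus
$|\cC|\le X^{1/2-\delta}$, since $k_0$ is large.

We now choose $(t_v)_{v\in V}$ by Lemma \ref{lemma: one degree}. Then
\eqref{equation: A} holds. To prove \eqref{equation: B}, let
$N_\alpha>2k$ and $k>2k_0$. For type II, part (2) of the lemma gives
$p_k(\alpha)\ll k^2\|\alpha\|\ll k^2N_\alpha$, as required. For type I
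with $n\le X^\beta$, we have $p_k(\alpha)=0$.

It remains to treat type I with $n>X^\beta$. Here part (2) gives
$S_\alpha(t)\ll k^2nX^{-\beta}$. We estimate $R_\alpha$ from
\eqref{equation: local term}. The places of degree at most $k/3$,
together with $v_0$, $v_k$ and, for even $k$, the place $v_{k/2}$,
contribute $O(knX^{-1/6})$. To the other places of degree $k/2$ we apply
part (3) of the lemma, as it was used in degree $k/2>k_0$. The
exceptional places contribute $O(knX^{-\beta/(4\nu)})$. At the others,
$$
 \chi_r(t_v^2)\ll X^{\beta/2}\le nX^{-\beta/2},
$$
so they contribute $O(nX^{-\beta/2})$. Altogether
$p_k(\alpha)\ll k^2nX^{-\epsilon}$. None of these implied constants
depends on $k_0$, $v_0$ or $C$. This proves \eqref{equation: B} and
completes the induction.

\subsubsection{The analytic properties}
We have $p_k(\alpha)=p_k^*(\alpha)$ for $k<N_\alpha/2$ by definition,
and for $k\ge N_\alpha/2$ by \eqref{equation: A}. Hence
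$L_\alpha=P_\alpha$. The symmetry of $P_\alpha$ reads
$$
 L_\alpha(u)=w_\alpha u^{N_\alpha}L_{\bar\alpha}(1/u),
$$
which is the required functional equation. The zeros were located above.
This proves (1) and (2) of the theorem.

Taking $\tau$ trivial, we have $|p_k(\alpha)|\le N_\alpha$ for all $k$.
So for each $r\in\cR$, the average of $\chi_r(t_v)$ over the places of
degree $k$ tends to $0$. This proves (3) by the Peter--Weyl theorem.

\subsubsection{Failure of automorphy}
Let $t^*$ generate a dense subgroup of $T$, so that $r(t^*)\ne1$ for all
$r\in\cR$. For a set $B$ of integers greater than $k_0$, let $\Pi_B$ be
a representation constructed as above, with $t_{v_k}=t^*$ for $k\in B$
and $t_{v_k}=1$ for $k\notin B$. The near equivalence class of $\Pi_B$,
or of any $r(\Pi_B)$, determines $B$ up to a finite set.

Let $H$ be $G$ or a general linear group. By \cite{Langlands}, every
automorphic representation $\pi$ of $H(\A)$ is a constituent of a
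representation induced from a cuspidal representation of a Levi
subgroup. There are countably many such cuspidal representations up to
twisting by complex powers of absolute values of rational characters.
Hence the Satake parameter of $\pi$ at almost every $v$ is the class of
$c_vz^{\deg v}$. Here $c_v$ and $z$ lie in a maximal torus of
$\widehat H$, and the family $(c_v)$ belongs to a fixed countable list.

Suppose that $\pi$ is nearly equivalent to $\Pi_B$, or to $r(\Pi_B)$,
for some $B$. Then for some $k$ the element $c_{v_k}z^k$ is conjugate
under the Weyl group to $1$, $t^*$ or $r(t^*)$. This leaves countably
many possibilities for $z$, and so for the near equivalence class of
$\pi$. Since $\cR$ is countable, (4) fails for only countably many sets
$B$. Among the others, we choose one in each class modulo finite sets.
This completes the proof of Theorem \ref{theorem 1}.
\qed

\subsection{Proof of Theorem \ref{theorem 2}}
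By Weyl's dimension formula, the nineteen groups listed are, up to
isomorphism, the almost simple complex groups that have a non-trivial
irreducible representation of dimension at most $8$. They include both
groups of rank one. For any other $\widehat G$, the rank is at least two
and $n_G\ge9$. Every $r\in\cR$ then satisfies $\dim r\ge4m_G+5$. We
apply Theorem \ref{theorem 1} with $M=m_G$ and with $\cT_0$ consisting
of the trivial character.
\qed

\end{document}
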